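\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=2.5em}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cone}{\mathcal C}

\title{The Anderson--Cheeger compactness theorem\\ for Lorentzian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

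\begin{document}
\maketitle

\begin{abstract}
We prove a Lorentzian version of the Anderson--Cheeger theorem. Lower bounds on the timelike Ricci curvature and on the timelike injectivity radius of an observer yield a chart of definite size in which the metric is bounded in $C^{0,1/2}\cap H^1$. No bound on the Riemann tensor is assumed. In contrast to the Riemannian case, the exponent $1/2$ cannot be improved, even for vacuum spacetimes. We deduce a compactness theorem for such metrics and a finiteness theorem for closed spatial slices. The proof turns the Riccati estimates used in low regularity singularity theorems into a Morrey estimate for the metric.
\end{abstract}

\section{Introduction}\label{sec:intro}

The compactness theorems of Riemannian geometry convert invariant bounds into control of the metric in suitable coordinates. The original results of Cheeger and Gromov assume a bound on the full curvature tensor. In General Relativity, the field equations and energy conditions only give access to the Ricci tensor, and typically only from one side. The Riemannian result that matches this kind of information is the following.

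\begin{Theorem}[Anderson--Cheeger \cite{AC}]\label{thm:AC}
Given $n$ and $K,i_0,V>0$, the class of closed Riemannian $n$-manifolds with $\Ric\ge -K$, injectivity radius at least $i_0$ and volume at most $V$ is precompact in the $C^{0,\alpha}$-topology for every $\alpha<1$. In particular, it contains only finitely many diffeomorphism types.
\end{Theorem}

Behind this theorem is a local statement: around each point there is a chart of definite size in which the metric satisfies a uniform H\"older bound. Estimates that only require a lower bound on the conjugate radius were found by Brocks~\cite{Brocks}, see also~\cite{DW}.

For Lorentzian metrics, uniform charts have been constructed by Anderson~\cite{And03} and by Chen and LeFloch~\cite{CL08,CL09}. These results assume that the full Riemann tensor is bounded in the frame of an observer. Anderson~\cite[Sec.~5]{And04} raised the problem of replacing this assumption by a condition on the Ricci tensor, such as the vacuum equations, together with a lower bound on the length of maximising timelike geodesics. Later work has controlled null cones by means of the curvature flux~\cite{KR}, and has developed Gromov--Hausdorff type convergence~\cite{MS,Ket}, comparison theory for Lipschitz metrics~\cite{BS}, and almost splitting under timelike sectional curvature bounds~\cite{GGMOWZ}. As far as we are aware, no Lorentzian counterpart of Theorem~\ref{thm:AC} has been available, even in vacuum. There are two obstacles.
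\begin{enumerate}
\item The Ricci tensor is not an elliptic operator on Lorentzian metrics, so the harmonic coordinates of~\cite{AC} give no gain in regularity.
\item The Lorentz group is not compact. A geodesic may become almost null, and then leave a given region after very little proper time.
\end{enumerate}

In this paper we prove such a counterpart and determine the optimal H\"older exponent. Under lower bounds on the timelike Ricci curvature and the timelike injectivity radius, the metric is controlled in $C^{0,1/2}\cap H^1$ (Theorem~\ref{thm:main}). No better modulus of continuity holds, even in vacuum (Theorem~\ref{thm:sharp}). So a Ricci bound does suffice for compactness, but the $W^{2,q}$-estimates that hold under a bound on the full curvature do not survive. The limits are continuous metrics with square integrable connection. This is the class of Geroch and Traschen~\cite{GT}, which also appears in Christodoulou's formulation of strong cosmic censorship~\cite{Chr}.

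Our starting point is the proof of the Hawking--Penrose theorem for $C^{1,1}$-metrics by Graf, Grant, Kunzinger and Steinbauer~\cite[Sec.~4]{GGKS}. They consider smooth approximating metrics, whose Ricci curvature is only bounded below. On a long geodesic segment without conjugate points they bound the expansion from \emph{both} sides, and then use the Raychaudhuri equation to pass from the trace to the whole solution of the matrix Riccati equation. They use this to produce conjugate points. We instead assume that there are none, and read the same estimates as a regularity theory. If $X$ is an irrotational timelike geodesic congruence with bounded expansion, the Raychaudhuri equation gives
\[
 \int_{B_\rho}|\nabla X|^2\le C\rho^{\,n-1}
\]
on small balls. By Morrey's lemma, the scalar product of two such congruences is H\"older continuous with exponent $1/2$. These scalar products are the components of the inverse metric when the potentials of the congruences are used as coordinates. This deals with (i). For (ii) we compare a geodesic with curves that traverse the same spatial path at a different speed.

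Several ingredients have precedents. Two-sided bounds for the Laplacian of a distance function, and the resulting bounds on Jacobi fields, appear in~\cite{AC,Brocks,DW}. Integral Hessian bounds from the Bochner formula are central to~\cite{CC}. The regularity of maximising curves in rough Lorentzian metrics is studied in~\cite{LLS}. Our examples are concentrating gravitational waves of the type considered in~\cite{LR}.

\medskip
We now fix our conventions. Spacetimes $(M,g)$ are smooth, time oriented, of dimension $n=m+1\ge2$ and of signature $(-,+,\dots,+)$. The sign of the curvature is such that the Jacobi equation reads $J''+R(J,\dot\gamma)\dot\gamma=0$. An \emph{observer} is a future directed unit timelike vector. The angle between two observers at a point is given by $\cosh\angle(v,w)=-g(v,w)$. We write $\gamma_v$ for the geodesic with initial velocity $v$, $\eta$ for the Minkowski metric, and $B_r(z)\subseteq\R^n$ for Euclidean balls, with $B_r=B_r(0)$.

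The results are stated in Section~\ref{sec:main}. Section~\ref{sec:riccati} contains the Riccati estimates and reduces the problem to metrics in Gaussian form. In Section~\ref{sec:lorentz} we show that geodesics cannot quickly become null, and in Section~\ref{sec:congruences} we construct congruences and prove the Morrey estimate. The main theorem and its corollaries are proved in Section~\ref{sec:proof}, and the optimality of the exponent in Section~\ref{sec:waves}. Appendix~\ref{app} supplies a result on maximising geodesics.

\section{The main result}\label{sec:main}

An injectivity radius in Lorentzian geometry has to refer to an observer, cf.~\cite{CL08}. Our version only involves timelike geodesics. For an observer $T\in T_pM$ and $L>0$, let
\[
 \cone(T,L):=\{sw:\ |s|<L,\ w\in T_pM \text{ an observer with } \angle(w,T)<1\},
\]
and let $\cone^+(T,L)$ be the part of this double cone where $s>0$.

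\begin{definition}\label{def:radius}
We say that $T$ has \emph{timelike conjugate radius at least $L$} if
\begin{enumerate}
\item $\exp_p$ is defined on $\cone(T,L)$, and
\item no timelike geodesic segment of length less than $2L$ in $\exp_p(\cone(T,L))$ contains a pair of conjugate points.
\end{enumerate}
If, in addition, $\exp_p$ is injective on $\cone^+(T,L)$, then $T$ has \emph{timelike injectivity radius at least $L$}.
\end{definition}

\begin{remark}
Condition (i) takes the place of completeness. Given (i), the other two conditions hold if the timelike geodesics of length less than $2L$ in some neighbourhood of $\exp_p(\cone(T,L))$ are maximising. As in Theorem~\ref{thm:AC}, the hypothesis concerns geodesics in all (timelike) directions and not just one through each point. The aperture $1$ of the cone can be replaced by any positive number, on which the constants will then depend.
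\end{remark}

Estimates in a chart are only meaningful once the freedom to boost the chart has been removed.

\begin{definition}\label{def:adapted}
Let $\gamma$ be a future directed unit speed timelike geodesic. A local diffeomorphism $\varphi\colon B_r\to M$ is \emph{adapted} to $\gamma$ at $\gamma(s_*)$ if $\varphi(0)=\gamma(s_*)$, $(\varphi^*g)(0)=\eta$, and $y^0=s-s_*$ along the lift of $\gamma(s)$ through $0$. Here $y^0,\dots,y^m$ are the standard coordinates on $B_r$.
\end{definition}

\begin{Theorem}[Anderson--Cheeger for Lorentzian metrics]\label{thm:main}
For all $n\ge2$ and $\kappa\ge0$ there are $r_0,C>0$ with the following property. Let $(M,g)$ be an $n$-dimensional spacetime, $T\in T_pM$ an observer and $L>0$. Suppose that
\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} $T$ has timelike conjugate radius at least $L$;
\item\label{A2} $\Ric(v,v)\ge-\kappa L^{-2}$ for all observers $v$ at points of $\exp_p(\cone(T,L))$.
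\end{enumerate}
Then there is a smooth local diffeomorphism $\varphi\colon B_{r_0L}\to M$, adapted to $\gamma_T$ at $\gamma_T(L/4)$, such that the matrix $(g_{\mu\nu})$ of $\varphi^*g$ is within $1/2$ of $\eta$ in operator norm and
\begin{align}
 |g_{\mu\nu}(y)-g_{\mu\nu}(y')|&\le C\Big(\frac{|y-y'|}{L}\Big)^{1/2},\label{eq:holder}\\
 \int_{B_\rho(y)\cap B_{r_0L}}\big(|\partial g_{\mu\nu}|^2+|\Ric_{\mu\nu}|\big)\,dy&\le C\,\frac{\rho^{\,n-1}}{L}\label{eq:morrey}
\end{align}
for all $y,y'\in B_{r_0L}$ and $\rho>0$. If $T$ has timelike injectivity radius at least $L$, then $\varphi$ is an embedding.
\end{Theorem}

For $\kappa=0$, condition~\ref{A2} is the strong energy condition. The theorem therefore applies to all vacuum spacetimes, with constants depending only on the dimension. Already in this case~\eqref{eq:holder} is optimal.

\begin{Theorem}\label{thm:sharp}
For $n\ge4$ there are Ricci-flat spacetimes $(M_k,g_k)$, $k\in\mathbb N$, with observers $T_k$ of timelike injectivity radius at least $1$, such that the following holds. If $r>0$ and $\omega(\rho)=o(\rho^{1/2})$ as $\rho\to0$, then for large $k$ there is no smooth embedding $\varphi\colon B_r\to M_k$ that is adapted to $\gamma_{T_k}$ at $\gamma_{T_k}(1/4)$ and satisfies $|(\varphi^*g_k)(y)-\eta|\le\omega(|y|)$ on $B_r$.
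\end{Theorem}

Theorem~\ref{thm:main} has the following local and global consequences.

\begin{Corollary}\label{cor:compact}
Let $(M_k,g_k,T_k)$ satisfy \ref{A1} and \ref{A2} with fixed $n,\kappa,L$, and let $\varphi_k$ be the maps from Theorem~\ref{thm:main}. Then a subsequence of $\varphi_k^*g_k$ converges on $B_{r_0L}$, in $C^{0,\alpha}$ for all $\alpha<1/2$ and weakly in $H^1$. The limit is a Lorentzian metric of class $C^{0,1/2}\cap H^1$ whose distributional Ricci tensor is a finite measure.
\end{Corollary}

\begin{Corollary}\label{cor:finite}
Fix $n\ge3$, $\kappa\ge0$ and $L,V>0$. Consider the $n$-dimensional spacetimes with $\Ric(v,v)\ge-\kappa L^{-2}$ for all observers $v$ that contain an open set $(-L,L)\times\Sigma$ such that
\begin{enumerate}
\item $\Sigma$ is closed and connected, and $g=-d\bar t^{\,2}+\bar g_{\bar t}$ on this set, with $\partial_{\bar t}$ future directed;
\item at each point of $\{-L/4\}\times\Sigma$, the observer $\partial_{\bar t}$ has timelike injectivity radius at least $L$;
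\item $\mathrm{vol}(\Sigma,\bar g_0)\le V$.
\end{enumerate}
Then the Riemannian manifolds $(\Sigma,\bar g_0)$ form a precompact class in the $C^{0,\alpha}$-topology for each $\alpha<1/2$, and only finitely many diffeomorphism types of $\Sigma$ occur.
\end{Corollary}

No bound on the curvature or on the second fundamental form of $\Sigma$ is assumed here.

\section{Riccati estimates and Gaussian cylinders}\label{sec:riccati}

We begin with the form of the estimates of~\cite[Sec.~4]{GGKS} that we will need. The norm $|U|$ is the Hilbert--Schmidt norm.

\begin{Lemma}\label{lem:riccati}
Let $U$ be a symmetric $m\times m$ solution of $U'+U^2+R=0$ on $(a,b)$, where $\tr R\ge-K$ and $K\ge0$. Then $\theta:=\tr U$ satisfies, for $a<s<t<b$,
\[
 |\theta(t)|\le\frac{m}{\min(t-a,\,b-t)}+\sqrt{mK},\qquad
 \int_s^t|U|^2\le\theta(s)-\theta(t)+K(t-s).
\]
\end{Lemma}
\begin{proof}
Taking the trace gives $\theta'\le K-|U|^2$, which implies the second estimate. Since $|U|^2\ge\theta^2/m$, the function $\psi:=\theta-\sqrt{mK}$ satisfies $\psi'\le-\psi^2/m$ wherever it is positive. If $\psi(t)>0$, then $\psi>0$ and $(1/\psi)'\ge1/m$ on $(a,t]$, so $\psi(t)\le m/(t-a)$. The lower bound for $\theta$ follows by considering $-U(-t)$.
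\end{proof}

\begin{definition}\label{def:cylinder}
Let $Q:=\{(t,x)\in\R\times\R^m:\ |t|<1,\ |x|<1\}$. A \emph{Gaussian cylinder} with constants $\Lambda\ge1$, $K\ge0$ is a smooth Lorentzian metric $g=-dt^2+g_t$ on $Q$, time oriented by $N:=\partial_t$, such that
\begin{enumerate}
\item $\Lambda^{-1}|\xi|\le|\xi|_{g_0}\le\Lambda|\xi|$ for all spatial vectors $\xi$;
\item $\Ric(v,v)\ge-K$ for all observers $v$;
\item no timelike geodesic in $Q$ contains a pair of conjugate points.
\end{enumerate}
\end{definition}

By scaling, it suffices to prove Theorem~\ref{thm:main} for $L=8$. The observers at $p$ form a hyperbolic space. We let $w(x)$ be the observer with normal coordinates $x\in\R^m$ about $T$.

\begin{Proposition}\label{prop:cylinder}
Assume \ref{A1} and \ref{A2} with $L=8$, and set $F(t,x):=\exp_p((2+t)w(x))$. Then $F\colon Q\to M$ is a local diffeomorphism, and $F^*g$ is a Gaussian cylinder with constants depending only on $n$ and $\kappa$.
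\end{Proposition}
\begin{proof}
Radial geodesics have no conjugate points, so $F$ is a local diffeomorphism. By the Gauss lemma, $F^*g=-dt^2+g_t$. Timelike geodesics in $Q$ have length at most $2$, so (ii) and (iii) are inherited from $M$.

For (i), fix $w=w(x)$ and use a parallel orthonormal frame of $\dot\gamma_w^\perp$. Let $A$ be the Jacobi tensor with $A(-6)=0$ and $A(0)=\mathrm{id}$. It is invertible on $(-6,8)$, and $U=A'A^{-1}$ is a symmetric solution of the Riccati equation there. Lemma~\ref{lem:riccati} gives $\int_0^2|U|^2\le C$, and hence $\|A\|,\|A^{-1}\|\le C$ on $[0,2]$. Since $U$ is symmetric,
\[
 J(s):=A(s)\int_0^sA^{-1}(A^{-1})^{\top}
\]
solves the Jacobi equation, with $J(0)=0$ and $J'(0)=\mathrm{id}$. At $s=2$ the integral is a positive definite matrix with eigenvalues in $[C^{-1},C]$. Thus $\|J(2)\|,\|J(2)^{-1}\|\le C$. Finally $|\xi|_{g_0}=|J(2)\,dw(\xi)|$, and $x\mapsto w(x)$ is bi-Lipschitz on the unit ball.
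\end{proof}

From now until the end of Section~\ref{sec:congruences}, and in Appendix~\ref{app}, $g$ is a Gaussian cylinder. Unless stated otherwise, constants depend only on $n,\Lambda,K$.

\begin{Lemma}\label{lem:time}
For $|t|,|t'|\le3/4$ we have $|\Div N|\le C$ and, at every $x$,
\begin{equation}\label{eq:time}
 |\xi|_{g_t}\le e^{C|t-t'|^{1/2}}|\xi|_{g_{t'}}.
\end{equation}
\end{Lemma}
\begin{proof}
Along each line $x=\mathrm{const}$, the shape operator $U=\nabla N$ is a symmetric solution of the Riccati equation on $(-1,1)$. Lemma~\ref{lem:riccati} bounds $\tr U$ on $[-3/4,3/4]$, as well as $\int_{-3/4}^{3/4}|U|^2$. Since $|\partial_t\log|\xi|_{g_t}|\le|U|$, the Cauchy--Schwarz inequality gives~\eqref{eq:time}.
\end{proof}

In particular, on $\{|t|\le3/4\}$ the Riemannian metric $h:=dt^2+g_t$ is uniformly equivalent to the Euclidean one, and causal curves satisfy $|dx/dt|\le C$. Note that we have no modulus of continuity for $g_t$ with respect to $x$.

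\section{The Lorentz factor along geodesics}\label{sec:lorentz}

The \emph{Lorentz factor} of an observer $v$ is $\Gamma(v):=-g(v,N)=dt(v)$. Its derivative along a geodesic involves $\nabla N$, which we only control along the integral curves of $N$. We will therefore argue variationally.

\begin{Proposition}\label{prop:lorentz}
There is $s_0>0$ such that, for each observer $v$ at a point of $B_{1/4}$ with $\Gamma(v)\le3$, the geodesic $\gamma_v$ is defined on $[-s_0,s_0]$, remains in $B_{1/2}$, and satisfies
\[
 |\Gamma(\dot\gamma_v(s))-\Gamma(v)|\le\tfrac14\qquad(|s|\le s_0).
\]
\end{Proposition}
\begin{proof}
Let $I\subseteq[-s_0,s_0]$ be a compact interval containing $0$ on which $\gamma_v$ is defined and $\Gamma(\dot\gamma_v)\le4$. Then $t$ varies by at most $8s_0$ on $I$, so $\gamma_v(I)\subseteq B_{1/3}$ if $s_0$ is small. It suffices to prove the estimate on $I$. Indeed, it keeps $\Gamma$ below $4$ and $\dot\gamma_v$ in a compact subset of $TQ$, so that $I$ can be enlarged to $[-s_0,s_0]$.

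Write this part of the geodesic as $t\mapsto(t,x(t))$, with speed
\[
 \nu(t):=|x'(t)|_{g_t}=(1-\Gamma^{-2})^{1/2}\le\nu_1:=\sqrt{15}/4.
\]
If $x'$ vanishes somewhere, the geodesic is an integral curve of $N$ and we are done. So assume that $x'\ne0$.

Let $\sigma$ be the restriction of the geodesic to an arbitrary subinterval $[t_0,t_0+r]$ of its $t$-range. Let $\mu(t):=|x'(t)|_{g_{t_0}}$ be the speed in the metric frozen at $t_0$, and $\bar\mu$ its mean over this subinterval. By~\eqref{eq:time}, $|\mu-\nu|\le Cr^{1/2}$. Write $x(t)=z(\ell(t))$, where $z$ is parametrised by $g_{t_0}$-arclength and $\ell(t)=\int_{t_0}^t\mu$. For $\lambda\in[0,1]$ set
\[
 \sigma_\lambda(t):=\Big(t,\ z\big((1-\lambda)\ell(t)+\lambda\bar\mu\,(t-t_0)\big)\Big).
\]
These curves have the same endpoints as $\sigma_0=\sigma$. By~\eqref{eq:time}, their speeds, and also $\mu$, are at most $e^{2Cr^{1/2}}\nu_1$. For small $s_0$ this is at most $\nu_2:=(1+\nu_1)/2<1$. Hence the $\sigma_\lambda$ are timelike, and Lemma~\ref{lem:max} shows that $\sigma$ is at least as long as $\sigma_1$.

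The function $f(\mu):=\sqrt{1-\mu^2}$ is Lipschitz on $[0,\nu_2]$ and satisfies $f''\le-1$. The speed of $\sigma_1$ differs from $\bar\mu$ by at most $Cr^{1/2}$. Therefore
\begin{align*}
 rf(\bar\mu)-Cr^{3/2}\le\mathrm{Length}(\sigma_1)\le\mathrm{Length}(\sigma)
 &\le\int_{t_0}^{t_0+r}f(\mu)\,dt+Cr^{3/2}\\
 &\le rf(\bar\mu)-\frac12\int_{t_0}^{t_0+r}(\mu-\bar\mu)^2\,dt+Cr^{3/2}.
\end{align*}
With $\bar\nu$ the mean of $\nu$, it follows that
\[
 \frac1r\int_{t_0}^{t_0+r}(\nu-\bar\nu)^2\,dt\le Cr^{1/2}.
\]
We conclude as in Campanato's lemma. The means of $\nu$ over an interval of length $r$ and over either of its halves differ by at most $Cr^{1/4}$. Summing over successive halves of $[t,t']$ that shrink to $t$, respectively to $t'$, gives $|\nu(t)-\nu(t')|\le C|t-t'|^{1/4}$. As $\Gamma=(1-\nu^2)^{-1/2}$ is Lipschitz in $\nu\in[0,\nu_1]$, it varies by at most $Cs_0^{1/4}$ on $I$. This is at most $1/4$ for small $s_0$.
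\end{proof}

We fix $s_0$, taking it so small that, in addition, $\gamma_v([-s_0,s_0])\subseteq B_{1/4}$ whenever $v$ as above is based at the origin.

\section{Geodesic congruences}\label{sec:congruences}

\begin{definition}
A \emph{congruence} is a smooth field of observers of the form $X=-\nabla u$. We call it \emph{$\Theta$-bounded} if $\Gamma(X)\le3$ and $|\Div X|\le\Theta$.
\end{definition}

By Lemma~\ref{lem:time}, $N=-\nabla t$ is a $C$-bounded congruence on $B_{1/2}$. We first show that there are such congruences in other directions, on a ball of definite size.

\begin{Lemma}\label{lem:exist}
There are $r_1,\Theta_1>0$ such that each observer $w$ at the origin with $\Gamma(w)\le3/2$ extends to a $\Theta_1$-bounded congruence on $B_{r_1}$.
\end{Lemma}
\begin{proof}
Let $a:=\gamma_w(-s_0/2)\in B_{1/4}$ and
\[
 E:=\{sv:\ s_0/4<s<3s_0/4,\ v\in T_aQ\text{ an observer with }\Gamma(v)<5/2\}.
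\]
By Proposition~\ref{prop:lorentz}, $\exp_a$ is defined on $E$. It is a local diffeomorphism there, because there are no conjugate points. Define $u(sv):=s$ and $\tilde t:=t\circ\exp_a-t(a)$ on $E$. By the Gauss lemma, $-\nabla u$ is the radial unit field for the metric $\exp_a^*g$. Proposition~\ref{prop:lorentz} shows that its Lorentz factor is less than $3$ and that
\begin{equation}\label{eq:ratio}
 \big|(\tilde t/u)(sv)-\Gamma(v)\big|\le\tfrac14 .
\end{equation}
The point $e_*:=\frac{s_0}2\dot\gamma_w(-s_0/2)$ belongs to $E$ and is mapped to the origin. Applying Proposition~\ref{prop:lorentz} to $w$, we see that $\tilde t/u\le7/4$ at $e_*$.

Now lift a straight segment from the origin, of Euclidean length less than $r_1$, through $\exp_a$, starting at $e_*$. The bound on the Lorentz factor gives $|du|_h\le C$, so $u$ and $\tilde t$ change by at most $Cr_1$ along the lift. For small $r_1$ we thus have $|u-s_0/2|\le s_0/8$ and $\tilde t/u\le2$ along the lift, and then $\Gamma(v)\le9/4$ by~\eqref{eq:ratio}. So the lift stays in a compact subset of $E$ and exists over the entire segment.

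These lifts define a smooth right inverse of $\exp_a$ on $B_{r_1}$. We use it to regard $u$ as a function on $B_{r_1}$, and set $X:=-\nabla u$. Then $X(0)=w$ and $\Gamma(X)\le3$. At the point $\exp_a(sv)$, $\Div X$ equals $\tr(J'J^{-1})(s)$, where $J$ is the Jacobi tensor along $\gamma_v$ with $J(0)=0$, $J'(0)=\mathrm{id}$. This tensor is invertible on $(0,s_0)$, and $s\in(s_0/4,3s_0/4)$. Hence Lemma~\ref{lem:riccati} bounds $\Div X$.
\end{proof}

The next result is the central estimate. Norms of tensors are taken with respect to $h$. The volume forms of $g$ and $h$ agree, and are comparable to Lebesgue measure.

\begin{Proposition}\label{prop:morrey}
Let $X,Y$ be $\Theta$-bounded congruences on $B_R$, $R\le1/2$, and let $f:=g(X,Y)$. Then, with constants that may depend on $\Theta$ but not on $R$:
\begin{enumerate}
\item If $B_{2\rho}(z)\subseteq B_R$, then
$\displaystyle\int_{B_\rho(z)}\big(|\nabla X|^2+|\Ric(X,X)|+|df|^2\big)\le C\rho^{\,n-1}$.
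\item If $z\in B_R$ and $|z-z'|<\frac12(R-|z|)$, then $|f(z)-f(z')|\le C|z-z'|^{1/2}$.
\item $|f-f(0)|\le CR^{1/2}$ on $B_R$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) The endomorphism $\nabla X$ is self-adjoint, annihilates $X$ and takes values in $X^\perp$. So $S:=\tr(\nabla X\circ\nabla X)$ is its squared norm for the Riemannian metric $g+2X^\flat\otimes X^\flat$. Since $\Gamma(X)\le3$, this metric is uniformly equivalent to $h$, and $|\nabla X|^2\le CS$. With $\theta:=\Div X$, the Raychaudhuri equation reads
\[
 S+\Ric(X,X)=-X(\theta)=\theta^2-\Div(\theta X).
\]
Let $0\le\zeta\le1$ be a cut-off function supported in $B_{2\rho}(z)$, equal to $1$ on $B_\rho(z)$, with $|d\zeta|\le C/\rho$. Then
\[
 \int\zeta\,\big(S+\Ric(X,X)+K\big)=\int\big(\zeta\theta^2+\theta X(\zeta)+K\zeta\big)\le C\rho^{\,n-1}.
\]
Both $S$ and $\Ric(X,X)+K$ are non-negative, so we obtain the bound for the first two terms. The same bound holds for $Y$, and $df=g(\nabla X,Y)+g(X,\nabla Y)$ satisfies $|df|\le C(|\nabla X|+|\nabla Y|)$.

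(ii) Let $\Omega$ be the ball of radius $\frac12(R-|z|)$ about $z$. The double of any ball in $\Omega$ lies in $B_R$. By (i) and the Cauchy--Schwarz inequality, the integral of $|df|$ over any ball of radius $\rho$ in $\Omega$ is at most $C\rho^{\,n-1+1/2}$. Morrey's lemma~\cite[Thm.~7.19]{GilTr} states that, under this condition, the oscillation of $f$ on each such ball is at most $C\rho^{1/2}$.

(iii) Apply (ii) to consecutive points of the sequence $(1-(3/4)^j)z$, $j\ge0$, and sum the resulting geometric series.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We now use the potentials of congruences as coordinates. For the sake of Corollary~\ref{cor:finite}, we allow some freedom in the choice of the time coordinate.

\begin{Proposition}\label{prop:chart}
Let $g$ be a Gaussian cylinder and $0<r\le1/2$. Let $X_0=-\nabla u_0$ be a $\Theta$-bounded congruence on $B_r$ with $u_0(0)=0$ and $X_0(0)=N$. Then there are $r_0,C>0$, depending only on $n,\Lambda,K,r,\Theta$, and a smooth embedding $\psi\colon B_{r_0}\to B_r$ with
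\[
 \psi(0)=0,\qquad u_0\circ\psi=y^0,\qquad(\psi^*g)(0)=\eta,
\]
such that $\psi^*g$ is within $1/2$ of $\eta$ and satisfies~\eqref{eq:holder} and~\eqref{eq:morrey} with $L=1$.
\end{Proposition}
\begin{proof}
Let $N,e_1,\dots,e_m$ be a $g$-orthonormal basis at the origin. Consider the observers
\begin{equation}\label{eq:observers}
 N,\qquad \sqrt2N\pm e_i,\qquad\sqrt2N+(e_i+e_j)/\sqrt2\quad(i<j).
\end{equation}
Extend the first by $X_0$, and the others by Lemma~\ref{lem:exist}. This gives finitely many congruences $X_a$ on $B_{r'}$, where $r':=\min(r,r_1)$. We number them so that $X_i(0)=\sqrt2N+e_i$ for $1\le i\le m$, and write $X_i=-\nabla u_i$ with $u_i(0)=0$. Define
\[
 y^0:=u_0,\qquad y^i:=\sqrt2\,u_0-u_i,\qquad g^{\mu\nu}:=g(\nabla y^\mu,\nabla y^\nu).
\]
At the origin, $\nabla y^0=-N$ and $\nabla y^i=e_i$, so $g^{\mu\nu}(0)=\eta^{\mu\nu}$.

The functions $g^{\mu\nu}$ and $dy^\mu(X_a)$ are fixed linear combinations of the $g(X_b,X_c)$. By Proposition~\ref{prop:morrey}(ii), they are uniformly bounded in $C^{0,1/2}(B_{r'/8})$. Hence there is a definite radius $r_2\le r'/8$ such that on $B_{r_2}$ they are as close as we wish to their values at the origin. In particular, we may assume that $(g^{\mu\nu})$ is invertible there, with inverse within $1/2$ of $\eta$.

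The differential $Dy$ with respect to the coordinates $(t,x)$ is bounded, because $\Gamma(X_a)\le3$. Moreover,
\[
 (\det Dy)^2=|\det(g^{\mu\nu})|\,\det g_t
\]
is bounded below on $B_{r_2}$. So $y$ is a local diffeomorphism with $\|(Dy)^{-1}\|\le C_1$ on $B_{r_2}$. Let $r_0:=r_2/(2C_1)$. Then the radial segments in $B_{r_0}$ lift through $y$ to curves in $B_{r_2}$ starting at the origin. This yields a smooth map $\psi\colon B_{r_0}\to B_{r_2}$ with $y\circ\psi=\mathrm{id}$. It is a $C_1$-Lipschitz embedding, and its Jacobian determinant is bounded above and below.

The matrix of $\psi^*g$ is the inverse of $(g^{\mu\nu})\circ\psi$, which gives~\eqref{eq:holder}. Since $\psi$ maps $B_\rho(y)\cap B_{r_0}$ into a ball of radius $C_1\rho$, Proposition~\ref{prop:morrey}(i) gives the bound on $\partial g_{\mu\nu}$ in~\eqref{eq:morrey}. (For $C_1\rho>r_2$ we apply it to $B_{r_2}$.)

Finally, a quadratic form that vanishes on all the vectors~\eqref{eq:observers} is zero. The components $dy^\mu(X_a)$ are close to their values at the origin, so $|\Ric_{\mu\nu}|\le C\sum_a|\Ric(X_a,X_a)|$ if $r_2$ was chosen small enough. Another application of Proposition~\ref{prop:morrey}(i) completes the proof of~\eqref{eq:morrey}.
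\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scale so that $L=8$, and let $F\colon Q\to M$ be as in Proposition~\ref{prop:cylinder}. Apply Proposition~\ref{prop:chart} to $F^*g$ with $u_0=t$ and $r=1/2$, and set $\varphi:=F\circ\psi$. Since $F(t,0)=\gamma_T(2+t)$, the map $\varphi$ is adapted to $\gamma_T$ at $\gamma_T(L/4)$. If $\exp_p$ is injective on $\cone^+(T,L)$, then $F$ and $\varphi$ are injective. Undoing the scaling gives the stated dependence on $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
The convergence follows from the Arzel\`a--Ascoli theorem and weak compactness in $H^1$. In particular, the Christoffel symbols converge weakly in $L^2$. Split the Ricci tensor into the part linear in the derivatives of the Christoffel symbols and the quadratic part. The quadratic parts are bounded in $L^1$, so by~\eqref{eq:morrey} the linear parts are too. These converge in distributions to the linear part for the limit metric, which is therefore a finite measure. The quadratic part for the limit metric lies in $L^1$.
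\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Scale so that $L=8$. Let $q\in\Sigma$, and let $F\colon Q\to M$ be the embedding from Proposition~\ref{prop:cylinder} for the observer $\partial_{\bar t}$ at $(-2,q)$. The integral curves of $X_0:=\partial_{\bar t}=-\nabla\bar t$ are geodesics. So $F(0)=(0,q)$ and, identifying $Q$ with its image, $X_0(0)=N$. Lemma~\ref{lem:riccati} bounds $\Div X_0$ on $\{|\bar t|<4\}$.

Let $R\le1/2$ be maximal such that $B_R\subseteq\{|\bar t|<4\}$ and $\Gamma(X_0)<2$ on $B_R$. On this ball $|\bar t|\le CR$. Proposition~\ref{prop:morrey}(iii) with $Y=N$ gives $\Gamma(X_0)\le1+CR^{1/2}$ there. By maximality, $R$ is bounded below by a constant depending only on $n$ and $\kappa$.

We may therefore apply Proposition~\ref{prop:chart} with $u_0=\bar t$. Restricting the resulting embedding to $\{y^0=0\}$, we obtain a chart of $\Sigma$ about $q$, on a ball of definite radius. In this chart $\bar g_0$ is within $1/2$ of the Euclidean metric and is uniformly bounded in $C^{0,1/2}$. In particular, metric balls of a definite radius have a definite volume, so the volume bound implies a diameter bound.

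The fundamental theorem of convergence theory~\cite[Thm.~11.3.6]{Pet} states that complete pointed Riemannian manifolds with such uniform $C^{0,1/2}$-charts about every point form a precompact class in the pointed $C^{0,\alpha}$-topology, $\alpha<1/2$. Together with the diameter bound, this gives both claims.
\end{proof}

\section{Plane waves}\label{sec:waves}

In this section we prove Theorem~\ref{thm:sharp}. To exclude \emph{all} adapted charts we use a coordinate independent obstruction, namely the algebraic relation between the time separations of $n+2$ points in Minkowski space.

Fix a non-zero function $\chi\in C_c^\infty((1/3,1))$ with $\chi\ge0$ and $\eps:=\int\chi'^2\le1/8$. For small $\lambda>0$, let $\delta:=\lambda^{1/2}$ and $\beta(u):=\delta\chi(u/\lambda)$, so that $\int\beta'^2=\eps$. Let $\Omega$ solve
\[
 \Omega''+\beta'^2\Omega=0,\qquad\Omega=1\ \text{ for }u\le0.
\]
As long as $\Omega$ is positive we have $-\eps\le\Omega'\le0$. Hence $1-\eps|u|\le\Omega\le1$ for $|u|<4$. On $M:=\{|u|<4\}\subseteq\R^n$, where $u=x^0-x^3$ and $v=x^0+x^3$, consider
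\[
 g_\lambda:=-du\,dv+a(u)^2(dx^1)^2+b(u)^2(dx^2)^2+\sum_{j\ge4}(dx^j)^2,\qquad a:=\Omega e^{\beta},\quad b:=\Omega e^{-\beta}.
\]
Its Ricci tensor is $-(a''/a+b''/b)\,du^2=-2(\Omega''/\Omega+\beta'^2)\,du^2=0$.

Along a geodesic, $\dot u$, $a^2\dot x^1$, $b^2\dot x^2$, the $\dot x^j$ $(j\ge4)$ and the norm of the velocity are constant. So two points with $\Delta u>0$ are joined by a unique geodesic, which depends smoothly on them, and timelike geodesics have no conjugate points. If the geodesic is timelike, its length $\tau$ is given by
\begin{equation}\label{eq:tau}
 \tau^2=\Delta u\Big(\Delta v-\frac{(\Delta x^1)^2}{\int a^{-2}du}-\frac{(\Delta x^2)^2}{\int b^{-2}du}\Big)-\sum_{j\ge4}(\Delta x^j)^2,
\end{equation}
with the integrals taken between the endpoints. Parametrising by $u$ and using the Cauchy--Schwarz inequality shows that no timelike curve between these points is longer.

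The $x^0$-axis $\gamma(s)=(s,0,\dots,0)$ is a geodesic. Let $T:=\dot\gamma(-1/4)$. Observers $w$ with $\angle(w,T)<1$ have $0<du(w)<3$, so their geodesics exist for $|s|<1$. Thus $T$ has timelike injectivity radius at least $1$, and $\gamma_T(1/4)$ is the origin.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We take the above spacetimes for a sequence $\lambda_k\to0$. For a symmetric array $(D_{ij})_{i,j=0}^{n+1}$ with zero diagonal, let
\[
 G(D):=\tfrac12\big(D_{0i}+D_{0j}-D_{ij}\big)_{i,j=1}^{n+1}.
\]
If $D_{ij}=\eta(z_i-z_j,z_i-z_j)$ for points $z_i\in\R^n$, then $G(D)$ is the Gram matrix of the $n+1$ vectors $z_i-z_0$, and so $\det G(D)=0$.

\smallskip\noindent\emph{Step 1: The determinant for $g_\lambda$.} In the $(x^0,x^1)$-plane choose
\[
 z_0=(-1,0),\quad z_1=(-\tfrac13,-\tfrac14),\quad z_2=(\tfrac13,\tfrac14),\quad z_3=(1,0),
\]
and let $z_{j+2}:=j\,\partial_0+\frac14\partial_j$ for $2\le j\le n-1$. These $n+2$ points are pairwise timelike related for $\eta$ and affinely span $\R^n$. Up to a factor, their only affine relation is $\sum\mu_iz_i=0$ with $\mu=(1,-1,-1,1,0,\dots,0)$.

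Let $P_i:=\lambda z_i$ and $D^\lambda_{ij}:=-\lambda^{-2}\tau(P_i,P_j)^2$ for $i<j$, extended symmetrically. For $|u|\le C\lambda$ we have $a,b=1\pm\delta\chi(u/\lambda)+O(\delta^2)$. So~\eqref{eq:tau} gives
\[
 D^\lambda_{ij}=D^0_{ij}+\delta q_{ij}+O(\delta^2),
\]
where $D^0$ is the Minkowski array of the $z_i$ and the $q_{ij}$ do not depend on $\lambda$. For $i<j\le3$, $q_{ij}$ equals $2(z_j^1-z_i^1)^2$ times the mean of $\chi$ over $[z_i^0,z_j^0]$. Among these, only $q_{13}$ and $q_{23}$ are non-zero, and both are positive.

The matrix $G(D^0)$ has rank $n$ and its kernel is spanned by $(\mu_1,\dots,\mu_{n+1})$. Its adjugate is therefore $c\,(\mu_i\mu_j)$ with $c\ne0$. Using $\sum\mu_i=0$, we find
\begin{equation}\label{eq:det}
 \det G(D^\lambda)=-c\,\delta\sum_{0\le i<j}\mu_i\mu_jq_{ij}+O(\delta^2)=c\,(q_{13}+q_{23})\,\delta+O(\delta^2).
\end{equation}

\smallskip\noindent\emph{Step 2: The determinant in a better chart.} Suppose that embeddings $\varphi$ as in the theorem exist for infinitely many $\lambda_k$. After shrinking $r$, we may assume that $y^0$ increases along future directed causal curves in $B_r$, and that these satisfy $|dy/dy^0|\le2$. As $\varphi$ is adapted, for small $\lambda$ the segment of $\gamma$ from $P_-:=\gamma(-2\lambda)$ to $P_+:=\gamma(n\lambda)$ lies in the chart, with $y^0(P_-)=-2\lambda$ and $y^0(P_+)=n\lambda$. Consequently, any causal curve from $P_-$ to $P_+$ that lies in $\varphi(B_r)$ lies in the compact set $\varphi(\overline{B_{C\lambda}})$.

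For $i<j$, consider the broken timelike geodesic through $P_-,P_i,P_j,P_+$. Scaling the spatial coordinates of $P_i$ and $P_j$ down to zero deforms it, through broken timelike geodesics, into the segment of $\gamma$. By the previous paragraph, lying in $\varphi(B_r)$ is an open and closed condition along this deformation. Hence the geodesic from $P_i$ to $P_j$ lies in $\varphi(\overline{B_{C\lambda}})$.

Let $Y_i:=\varphi^{-1}(P_i)$ and $Z:=Y_j-Y_i$. On $\overline{B_{C\lambda}}$, the metric $\varphi^*g_\lambda$ lies between the constant metrics $\eta\pm\eps'|\cdot|^2$, where $\eps'=o(\delta)$. Comparing with the lower one gives
\[
 \tau(P_i,P_j)^2\le-\eta(Z,Z)+\eps'|Z|^2 .
\]
Since $\tau(P_i,P_j)\ge C^{-1}\lambda$ and $|Z|\le C\lambda$, it follows that the straight segment from $Y_i$ to $Y_j$ is timelike for $\varphi^*g_\lambda$. As the geodesic maximises, $\tau(P_i,P_j)^2\ge-\eta(Z,Z)-\eps'|Z|^2$.

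Thus $D^\lambda$ differs by $o(\delta)$ from the Minkowski array of the bounded points $Y_i/\lambda$. Therefore $\det G(D^\lambda)=o(\delta)$, contradicting~\eqref{eq:det}.
\end{proof}

\begin{remark}
As $\lambda\to0$, $g_\lambda$ converges uniformly to the plane wave with $a=b=1-\eps\max(u,0)$, whose Ricci tensor is $2\eps\,du^2$ times the Dirac measure at $u=0$. So a limit of vacuum metrics satisfying our hypotheses may carry a shell of null dust, as in~\cite{LR}.
\end{remark}

\appendix
\section{Maximising geodesics in a Gaussian cylinder}\label{app}

The following is a local form of the lifting argument behind the Lorentzian Cartan--Hadamard theorem, cf.~\cite[Ch.~11]{BEE}. It does not depend on Sections~\ref{sec:lorentz}--\ref{sec:waves}.

\begin{Lemma}\label{lem:max}
There is $c_1>0$ with the following property. Let $\sigma$ be a future directed timelike geodesic segment starting in $B_{1/2}$, along which $t$ increases by at most $c_1$. Let $\sigma_\lambda$, $\lambda\in[0,1]$, be a smooth family of future directed timelike curves in $Q$ with common endpoints and $\sigma_0=\sigma$. Then $\mathrm{Length}(\sigma_1)\le\mathrm{Length}(\sigma)$.
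\end{Lemma}
\begin{proof}
Choose $c_1$ so that future directed causal curves from $B_{1/2}$ remain in $\{|t|,|x|\le3/4\}$ while $t$ increases by at most $3c_1$. Extend $\sigma$ slightly to the past, to a point $a\in B_{1/2}$ such that all $\sigma_\lambda$ lie in $\{t<t(a)+2c_1\}$. Let $E\subseteq T_aQ$ be the open set of future directed timelike vectors in the domain of $\exp_a$. Since there are no conjugate points, $\exp_a|_E$ is a local diffeomorphism. The curve $\sigma$ lifts to a radial segment in $E$, from $v_0$ to $v_1$, say.

By the Gauss lemma, $u(v):=\sqrt{-g(v,v)}$ has unit timelike gradient for $\exp_a^*g$. By the reverse Cauchy--Schwarz inequality, the increase of $u$ along any lift of a future directed timelike curve is at least the length of that curve.

We claim that each $\sigma_\lambda$ lifts to $E$ starting at $v_0$. Suppose that the lift $v(s)$ exists for $s<s_*$, and let $s_j\nearrow s_*$. Passing to a subsequence, $v(s_j)/|v(s_j)|$ converges to a future directed causal vector $e$. The geodesic $\gamma_e$ reaches the level $t=t(a)+3c_1$ at some finite parameter $b$. Otherwise, as $|dx/dt|\le C$, it would have a future endpoint in $Q$, and would be extendible as a geodesic~\cite[Lemma~5.8]{ON}.

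By continuous dependence on initial data and the monotonicity of $t$, we have $|v(s_j)|<b$ for large $j$. So a subsequence of $v(s_j)$ converges to some $v_*$ in the domain of $\exp_a$. Since $u(v_*)\ge u(v_0)>0$, we have $v_*\in E$. The local inverse of $\exp_a$ near $v_*$ then continues the lift to $s_*$, which proves the claim.

The lifts depend continuously on $\lambda$, and their endpoints lie in a discrete fibre of $\exp_a|_E$. So they all end at $v_1$, and
\[
 \mathrm{Length}(\sigma_1)\le u(v_1)-u(v_0)=\mathrm{Length}(\sigma).\qedhere
\]
\end{proof}

\end{document}
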